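\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Very free rational curves of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifolds, very free rational curves, pseudoindex, smoothing of combs}
\subjclass{Primary 14J45, Secondary 14M22}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies the quantitative side of rational connectedness. Two
general points of a Fano manifold $X$ lie on an irreducible rational
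curve, and we ask how large the anticanonical degree of that curve has to
be. Equivalently, we ask for the least degree $d(X)$ of a very free
rational curve on $X$.

In Picard number one, $d(X)$ is at most quadratic in $n=\dim X$, by work
of Campana, Nadel and Koll\'ar--Miyaoka--Mori; see \cite[V.2]{K96}. For
arbitrary Picard number, Koll\'ar, Miyaoka and Mori \cite{KMM92} obtained
a bound that is doubly exponential in $n$. We know of no published bound
of smaller order. Theorem~\ref{thm:main} removes one exponential: every
Fano manifold satisfies
$$
d(X)<(n+1)^{n+1}.
$$
Exponential growth does occur. If $X$ has pseudoindex $\iota$, the
exponent drops to $n/\iota+3/2$.

As a first application, we determine the growth of the largest value
$d(n,\iota)$ that $d(X)$ takes in dimension $n$ and pseudoindex at least
$\iota$, provided that $\iota$ is at least a fixed positive power of $n$.
Theorem~\ref{thm:growth} shows that $\log d(n,\iota)$ has order
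$(n/\iota)\log n$ for $n^{\varepsilon}\le\iota\le n/2$, and that
$$
\log d(n,\iota)\sim\frac{n}{\iota}\log n
\qquad\text{if } \iota=n^{1-o(1)} \text{ and } \iota=o(n).
$$
For bounded pseudoindex we fall short of a complete answer. There our
upper and lower estimates for $\log d(n,\iota)$ differ by a factor of
order $\log n$.

We then bound the degree of an irreducible rational curve through an
arbitrary finite set of points. The last subsection records the resulting
estimate for $(-K_X)^n$.

We work over $\C$. Standard facts on deformations of rational curves can
be found in \cite{K96} and \cite{D01}, and those on stable maps in
\cite{FP97}.

\section{Chains of rational curves}

In this section we construct a very free curve from a chain of rational
curves. Throughout, $X$ is a Fano manifold of dimension $n$. We first fix
some terminology.

\begin{notation}\label{not:curves}
A rational curve is a non-constant morphism $f:\P^1\to X$. We write $[f]$
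for the numerical class of $f_*\P^1$ and put $\deg f:=-K_X\cdot[f]$. The
pseudoindex $\iota$ is the least degree of a rational curve. The curve $f$
is free if $f^*T_X$ is globally generated, and very free if $f^*T_X$ is
ample.

The non-free curves are contained in a countable union $N$ of proper
closed subsets of $X$ \cite[II.3.11]{K96}. We fix such a union and call a
rational curve ``ordinary'' if its image is not contained in $N$. Ordinary
curves are free. Nothing below depends on the choice of $N$, so we may
enlarge it when convenient.
\end{notation}

\begin{notation}
A ``chain'' from $y$ to $y'$ is a sequence of rational curves
$g_1,\dots,g_\ell$, its links, together with points
$y=y_0,y_1,\dots,y_\ell=y'$ such that
$$
g_i(0)=y_{i-1}\neq y_i=g_i(\infty).
$$
Its degree is $\sum\deg g_i$. We call a link $g$ ``taut'' if the scheme of
morphisms $\P^1\to X$ that agree with $g$ at $0$ and $\infty$ has
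dimension one at $g$.
\end{notation}

\begin{lem}\label{lem:taut}
Every chain can be replaced by a chain with the same end points, no larger
degree, and taut links. A taut link $g$ satisfies
\begin{equation}\label{eq:taut}
\deg g\le\dim_g\Hom(\P^1,X,\infty\mapsto g(\infty))\le n+1 .
\end{equation}
\end{lem}

\begin{proof}
If $g$ is not taut, Mori's bend-and-break \cite[prop.~3.2]{D01} gives a
connected, non-integral, effective rational $1$-cycle of class $[g]$
through $g(0)$ and $g(\infty)$. We can thus replace $g$ by a chain of
degree at most $\deg g$ whose links have strictly smaller degree. The
first claim follows by induction on the degree of the link.

The left inequality in \eqref{eq:taut} is the usual deformation estimate.
For the right one, evaluate at $0$. The fiber of this evaluation has
dimension one at $g$.
\end{proof}

We can now state the main theorem.

\begin{thm}\label{thm:main}
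Let $X$ be a Fano manifold of dimension $n$ and pseudoindex $\iota$, and
set $k:=\lfloor n/\iota+1/2\rfloor$. Then $X$ contains a very free
rational curve of degree less than $(n+1)^{k+1}$. In particular,
$d(X)<(n+1)^{n+1}$.
\end{thm}

The outline of the proof, connecting by a chain and then smoothing combs,
is that of \cite{KMM92}. Their chains have exponentially many links, and
the degree is multiplied by an exponential factor at each link. We use at
most $2n/\iota$ links, lose only a factor of about $n+1$ at each, and
traverse only half of the chain from either end.

\subsection{Short chains}

We start with a rational curve of uncontrolled degree through two given
points and let their preimages on $\P^1$ collide. The dimension count
takes place in a space of polynomial vectors that may have common zeros.
These are the quasi-maps used by Givental \cite{G96} and, with a base
point, by Finkelberg and Mirkovi\'c \cite{FM99}. Degenerations of the
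marked points on the source also underlie the bend-and-break estimates of
\cite{JLR25}.

\begin{prop}\label{prop:chain}
Any two distinct points $y,y'\in X$ are joined by a chain of degree at
most $2n$ with taut links. Such a chain has at most $2n/\iota$ links.
\end{prop}

\begin{proof}
By lemma~\ref{lem:taut}, it is enough to find any chain of degree at most
$2n$. Suppose that there is none.

Embed $X\subset\P^s$ by $|-mK_X|$ for some $m>0$. Choose a point
$x\notin N\cup\{y,y'\}$ and a vector $\hat x\in\C^{s+1}$ representing it.
Let $H_d$ be the scheme of morphisms $f:\P^1\to X$ of degree $d\ge0$ with
$f(\infty)=x$. As $x\notin N$, it is empty or smooth of dimension $d$.
Each $f\in H_d$ is given by a unique vector of polynomials
$$
P_f(w)=\hat x\,w^{md}+(\text{terms of lower degree})
$$
without common zeros. Let $A$ be the affine space of all polynomial
vectors with this leading term.

By \cite{C92} and \cite{KMM92}, $X$ is rationally connected, so any finite
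subset of $X$ lies on a rational curve \cite[IV.3.9]{K96}. Hence, for some
$d$, the set
$$
\{(f,z,z')\in H_d\times\C^2 : f(z)=y,\ f(z')=y'\}
$$
is not empty. Let $M$ be one of its irreducible components, so that
$\dim M\ge d+2-2n$. We identify $f$ with $P_f$ and denote by $\overline M$
the closure of $M$ in $A\times\C^2$. The action
$$
\lambda\cdot(P(w),z,z')=(\lambda^{md}P(w/\lambda),\lambda z,\lambda z')
$$
of $\C^*$ preserves $M$. Letting $\lambda$ tend to $0$, we find that
$(\hat x\,w^{md},0,0)\in\overline M$. The function $z-z'$ therefore has a
zero on $\overline M$, and its zero set $Z\subset\overline M$ satisfies
\begin{equation}\label{eq:Z}
\dim Z\ge d+1-2n .
\end{equation}

Take any point $(P,z,z)\in Z$. Dividing by the greatest common divisor of
the entries, we write
\begin{equation}\label{eq:factor}
P=\prod_{j=1}^r(w-a_j)^{\mu_j}\cdot P_{f_0},
\end{equation}
where the $a_j$ are distinct, the $\mu_j$ are positive, and
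$f_0:\P^1\to X$ is a possibly constant morphism with $f_0(\infty)=x$.

Choose a morphism from a smooth pointed curve $(T,0)$ to $\overline M$
that sends $0$ to $(P,z,z)$ and $T\setminus\{0\}$ into $M$. It defines a
rational map $\P^1\times T\dashrightarrow X$ whose base scheme is
supported at the points $(a_j,0)$. Blow up points until the base ideal is
invertible. We get a morphism $\varphi:S\to X$, and $\varphi^*\O_X(1)$ is
the pull-back of $\O_{\P^1}(md)$ twisted by $-\sum E_j$, where $E_j$ is the
part of the base divisor over $(a_j,0)$. Write the fiber of $S$ over $0$
as $F+\sum F_j$, where $F$ is the strict transform of $\P^1\times\{0\}$
and $F_j$ lies over $(a_j,0)$. Since $E_j$ has degree zero on the whole
fiber,
$$
\varphi^*\O_X(1)\cdot F_j=-E_j\cdot F_j=E_j\cdot F=\mu_j .
$$
Thus $\mu_j=me_j$, where $e_j:=-K_X\cdot\varphi_*F_j$ is a positive
integer, and $f_0$ has degree $d-\sum e_j$.

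The two marked points give sections of $S\to T$ that $\varphi$ contracts
to $y$ and to $y'$. Both pass through points over $(z,0)$. Since
$y\ne y'$, the number $z$ must be one of the $a_j$, say $z=a_1$. Moreover,
$\varphi(F_1)$ is a connected union of rational curves containing $y$ and
$y'$. Our assumption gives $e_1\ge 2n+1$.

By \eqref{eq:factor}, the point $(P,z,z)$ is determined by $f_0$, the
$a_j$ and the $e_j$. There are finitely many possibilities for
$(r,e_1,\dots,e_r)$. Each of them accounts for a set of dimension at most
$$
\Bigl(d-\sum_{j=1}^r e_j\Bigr)+r\le d-e_1+1\le d-2n .
$$
This contradicts \eqref{eq:Z}.
\end{proof}

\subsection{Moving a free curve along a link}

The inner links of a chain need not be free. The next lemma carries an
ordinary curve from one end of a link to the other. It rests on the
principle that a comb with sufficiently many free teeth has a smoothable
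subcomb; see \cite{KMM92} and \cite[II.7.9]{K96}. The point here is that a
single smoothing suffices, because a curve that absorbs an ordinary tooth
is itself ordinary.

\begin{lem}\label{lem:move}
Let $g$ be a taut link from $y$ to $y'$, and let $h$ be an ordinary curve
through $y$. Then there is an ordinary curve $h'$ through $y'$ with
$$
[h']=[g]+s\,[h]\qquad\text{for some } 1\le s\le n+2-\deg g .
$$
In particular, $\deg h'\le(n+1)\deg h+1$.
\end{lem}

\begin{proof}
Put $e:=\deg g$ and $\Delta:=\deg h$, and define $r$ by
$$
\dim_g\Hom(\P^1,X,\infty\mapsto y')=e+r-1 .
$$
By \eqref{eq:taut}, we have $1\le r\le n+2-e$.

We may assume that $h(0)=y$. Evaluation at $0$ is a smooth morphism on the
space of free curves. So the pairs $(z,\tilde h)$ with $\tilde h$ free and
$\tilde h(0)=g(z)$ form a scheme that is smooth over the $z$-line. Let $Q$
be its irreducible component through $(0,h)$. For each of the closed sets
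that make up $N$, the condition that it contain the image of $\tilde h$ is
closed on $Q$ and fails at $(0,h)$. Very general members of $Q$ are
therefore ordinary. Choose $r$ of them, $(z_j,h_j)$, with distinct
$z_j\neq\infty$. Attach $h_j$ to $g$ at $z_j$ and mark the point $\infty$
of the handle $g$. This gives a stable map $\kappa$ of genus zero.

Let $\mc M$ be the stack of one-pointed stable maps of genus zero that
send the marked point to $y'$. The deformation estimate for stable maps
gives
$$
\dim_\kappa\mc M\ge(e+r\Delta+n-2)-n=e+r\Delta-2 .
$$
Now consider the deformations of $\kappa$ in which all $r$ nodes persist.
Up to reparametrization, the handle moves in dimension $e+r-3$. Each tooth
is free, so it contributes $\Delta-2$ parameters, plus one for the point
of attachment. These deformations thus have dimension
$$
(e+r-3)+r(\Delta-1)=e+r\Delta-3 .
$$
Hence $\kappa$ has a deformation in $\mc M$, over a smooth pointed curve
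$(T,0)$, in which $s\ge1$ of the nodes are smoothed.

After a base change and shrinking of $T$, we can cut the family along the
persisting nodes. Keep the part that carries the marked point. Its total
space $S$ is an irreducible surface with general fiber $\P^1$, and its
special fiber consists of the handle and $s$ teeth. The general fiber
gives a rational curve through $y'$ of class $[g]+s[h]$.

The image of $S$ contains an ordinary tooth. Each of the closed sets that
make up $N$ therefore contains the images of only finitely many fibers,
and a very general fiber is the required curve $h'$. Finally,
$e+(n+2-e)\Delta\le(n+1)\Delta+1$, because $e$ and $\Delta$ are positive
integers.
\end{proof}

Define integers $\Delta_1:=n+1$ and $\Delta_{i+1}:=(n+1)\Delta_i+1$. Then
$n\Delta_i+1=(n+1)^{i-1}(n^2+n+1)$, so that
\begin{equation}\label{eq:Delta}
n\Delta_i<(n+1)^{i+1}.
\end{equation}

\begin{prop}\label{prop:walk}
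Let $g_1,\dots,g_\ell$ be a chain with taut links and points
$y_0,\dots,y_\ell$, where $y_0\notin N$. Then there are ordinary curves
$h_1,\dots,h_\ell$ such that, for every $i$,
\begin{enumerate}
\item $h_i$ passes through $y_i$ and $\deg h_i\le\Delta_i$;
\item $[g_i]$ is an integral linear combination of $[h_1],\dots,[h_i]$.
\end{enumerate}
\end{prop}

\begin{proof}
The curve $h_1:=g_1$ is ordinary, and its degree is at most $n+1$ by
\eqref{eq:taut}. To obtain $h_i$, apply lemma~\ref{lem:move} to $g_i$ and
$h_{i-1}$. Then $[g_i]=[h_i]-s[h_{i-1}]$ for some integer $s$.
\end{proof}

\subsection{A numerical criterion}

We will use only the numerical classes of the curves just constructed. The
following criterion makes this possible. It adapts the argument of
Campana, Nadel and Koll\'ar--Miyaoka--Mori for Picard number one, in which
the locus of curves through a point is enlarged step by step; compare
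\cite[IV.4]{K96}.

\begin{lem}\label{lem:divisor}
For every $\Delta>0$, at least one of the following holds.
\begin{enumerate}
\item There is a very free curve of degree at most $n\Delta$.
\item There is a prime divisor $D\not\subset N$ such that $D\cdot[g]=0$
for every free curve $g$ of degree at most $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that a free curve of degree at most $\Delta$ exists, since
otherwise (2) is clear. For a free curve $f$, let
$\mc P_f\subset f^*T_X$ be the sum of the summands of positive degree, and
let $\delta(f)\ge1$ be its rank. The quotient $f^*T_X/\mc P_f$ is trivial.
For a subspace $V\subset T_X|_{f(0)}$, the evaluation map
$$
\{\sigma\in H^0(f^*T_X):\sigma(0)\in V\}\longrightarrow T_X|_{f(\infty)}
$$
therefore has rank
\begin{equation}\label{eq:rank}
\delta(f)+\dim V-\dim(V\cap\mc P_f|_0).
\end{equation}
Take $V=0$ and use generic smoothness. It follows that an irreducible
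component of the space of free curves with prescribed value at $0$ sweeps
out a locus whose dimension is the maximum of $\delta$ on that component.

Among all free curves with $\deg f\le\delta(f)\Delta$, choose one for
which $\delta:=\delta(f)$ is largest. If $\delta=n$, then (1) holds.
Assume that $\delta<n$.

By semicontinuity and maximality, the free curves $f'$ with
$\deg f'=\deg f$ and $\delta(f')=\delta$ form an open subset
$U\subset\Hom(\P^1,X)$. Evaluation at $0$ is smooth on $U$, so we may
assume that $x:=f(0)\notin N$. Choose a smooth locally closed subvariety
$B\ni x$ of dimension $n-\delta-1$ with $T_B|_x\cap\mc P_f|_0=0$. Let
$U_B$ be the connected component containing $f$ of the smooth scheme
$\{f'\in U:f'(0)\in B\}$. By \eqref{eq:rank}, evaluation at $\infty$ has
rank at most $n-1$ everywhere on $U_B$, and rank $n-1$ at $f$. The closure
$D$ of its image is thus a prime divisor. The reparametrizations that fix
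$0$ preserve $U_B$, so $D$ contains the images of all members of $U_B$. In
particular $x\in D$, and $D\not\subset N$.

Suppose that $D\cdot[g]\ne0$ for a free curve $g$ of degree at most
$\Delta$. A general deformation of a free curve is not contained in $D$,
and it avoids any given closed set of codimension two \cite[II.3.7]{K96}.
After deforming and reparametrizing $g$, we may therefore assume that
$g(\P^1)\not\subset D$ and that $g(0)=f'(\infty)$ for some $f'\in U_B$.

Let $\kappa$ be the stable map obtained by gluing $f'$ and $g$ at this
point. Mark the point $0$ on the source of $f'$, and put $b:=f'(0)$. Since
both curves are free, $H^1(\kappa^*T_X(-0))=0$. So the deformations of
$\kappa$ that send the marked point to $b$ are unobstructed, and the
general one is a free curve with irreducible source. Let $\Lambda$ be the
closure of the locus swept out by these free curves. It is irreducible,
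and it contains the images of all small deformations of $\kappa$ that fix
$b$.

As $g$ is free, every small deformation of $f'$ that fixes $b$ extends to
a deformation of $\kappa$. Such deformations of $f'$ belong to $U_B$ and
sweep out a set of dimension $\delta$. Hence
$\dim(\Lambda\cap D)\ge\delta$. But $\Lambda$ also contains $g(\P^1)$,
which does not lie in $D$. It follows that $\dim\Lambda\ge\delta+1$.
Consequently there is a free curve $f''$ with
$$
\delta(f'')\ge\delta+1
\quad\text{and}\quad
\deg f''=\deg f+\deg g\le(\delta+1)\Delta ,
$$
contrary to the choice of $f$. Thus (2) holds.
\end{proof}

\subsection{Proof of theorem~\ref{thm:main}}

By \eqref{eq:taut} we have $\iota\le n+1$, so $k\ge1$. Apply
lemma~\ref{lem:divisor} with $\Delta=\Delta_k$. In case (1), the theorem
follows from \eqref{eq:Delta}. It remains to exclude a divisor $D$ as in
case (2).

Choose points $y\in D\setminus N$ and $y'\notin D\cup N$. By
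proposition~\ref{prop:chain}, they are joined by a chain with taut links
$g_1,\dots,g_\ell$, where $\ell\le2n/\iota$. Since
$\lceil\ell/2\rceil\le k$, every link is among the first $k$ or among the
last $k$. Apply proposition~\ref{prop:walk} to the chain and to its
reverse. It shows that each $[g_i]$ is a linear combination of classes of
free curves of degree at most $\Delta_k$. Therefore $D\cdot[g_i]=0$ for
all $i$.

A link that meets $D$ is then contained in $D$. Starting from $y$, we see
that the whole chain lies in $D$. This is impossible, because
$y'\notin D$.\hfill\qed

\section{Applications}

\subsection{The growth of the minimal degree}

Let $d(n,\iota)$ be the maximum of $d(X)$ over all Fano manifolds of
dimension $n$ and pseudoindex at least $\iota$. To bound it from below we
use towers of projective bundles. The construction goes back to Batyrev
and Debarre, who used it to produce Fano manifolds of large anticanonical
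degree; see \cite[sect.~5.11]{D01}.

\begin{thm}\label{thm:growth}
For all integers $\iota\ge1$ and $a\ge2$ with $a+\iota-1\le n$, we have
\begin{equation}\label{eq:growth}
a^{\lfloor n/(a+\iota-1)\rfloor}<d(n,\iota)<(n+1)^{\lfloor n/\iota+3/2\rfloor}.
\end{equation}
In particular, the following holds.
\begin{enumerate}
\item For $n\ge3$, we have $3^{\lfloor n/3\rfloor}<d(n,1)<(n+1)^{n+1}$.
\item If $\varepsilon>0$ and $n^\varepsilon\le\iota\le n/2$, then
$$
\frac{\varepsilon}{4}\cdot\frac n\iota\log n
\le\log d(n,\iota)\le
4\cdot\frac n\iota\log n .
$$
\item If $n/\iota\to\infty$ and $\log\iota/\log n\to1$, then
$\log d(n,\iota)\sim(n/\iota)\log n$.
\end{enumerate}
\end{thm}

\begin{proof}
The upper bound in \eqref{eq:growth} is theorem~\ref{thm:main}. For the
lower bound, put $c:=a+\iota-1$, $m:=\lfloor n/c\rfloor$ and
$n_j:=n-(m-j)c$ for $1\le j\le m$. Note that $n_1\ge c$. Let
$X_1:=\P^{n_1}$, with hyperplane class $L_1$. Inductively, let
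$$
X_{j+1}:=\P_{X_j}\bigl(\O^{\oplus c}\oplus\O(aL_j)\bigr)
$$
be the bundle of one-dimensional quotients, with tautological class
$L_{j+1}$. Then $\dim X_j=n_j$. We pull all classes back to $X:=X_m$.

The $L_j$ are nef and their sum is ample. The canonical bundle formula for
projective bundles gives
$$
-K_X=(n_1+1)L_1+\sum_{j=2}^m\bigl((c+1)L_j-aL_{j-1}\bigr).
$$
Here every $L_j$ has total coefficient at least $c+1-a=\iota$, and $L_m$
has coefficient at least $c+1>a$. Thus $X$ is a Fano manifold of
pseudoindex at least $\iota$.

Let $f$ be a very free curve on $X$. Its projection to $X_1$ is not
constant, so $L_1\cdot[f]\ge1$. The class $L_{j+1}-aL_j$ is effective,
since it is represented by $\P(\O^{\oplus c})\subset X_{j+1}$. A free
curve has non-negative degree on every effective divisor, and therefore
$L_{j+1}\cdot[f]\ge a\,L_j\cdot[f]$. We conclude that
$\deg f\ge(c+1)a^{m-1}>a^m$. This proves \eqref{eq:growth}.

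For (1), take $a=3$. For (2), take $a=\iota$ and note that
$\lfloor n/(2\iota-1)\rfloor\ge n/(4\iota)$. For (3), take
$a=\lceil\iota/\log\iota\rceil$, so that $a+\iota-1\sim\iota$ and
$\log a\sim\log n$.
\end{proof}

\begin{rem}
For fixed $t$, the Fano manifolds of pseudoindex at least $n/t$ contain
very free curves of degree less than $(n+1)^{t+3/2}$, which is polynomial
in $n$. At the other extreme, we do not know whether $d(n,1)\le C^n$ holds
for an absolute constant $C$.
\end{rem}

\subsection{Rational curves through given points}

Proposition~\ref{prop:walk} reaches every point of $X$, however special.
This yields an effective form of the theorem of Koll\'ar, Miyaoka and Mori
that any finite subset lies on a very free curve.

\begin{thm}\label{thm:points}
Let $X$ be a Fano manifold of dimension $n$ and pseudoindex $\iota$. Any
$m\ge2$ distinct points $y_1,\dots,y_m\in X$ lie on a very free rational
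curve of degree less than $2m(n+1)^{2n/\iota+1}$.
\end{thm}

\begin{proof}
Put $\beta:=(n+1)^{2n/\iota+1}$. Let $y\in X$ be any point and
$G\subsetneq X$ a closed subset. Add $G\cup\{y\}$ to $N$, and join a point
outside $N$ to $y$ by proposition~\ref{prop:chain}. By
proposition~\ref{prop:walk} and \eqref{eq:Delta}, there is a free curve
through $y$ that has degree less than $\beta$ and is not contained in $G$.

By theorem~\ref{thm:main}, there are very free curves of degree less than
$\beta$. The pairs $(v(0),v(\infty))$, where $v$ runs through these
curves, form a non-empty open set $W\subset X\times X$. Let $W_1$ be its
projection to the first factor.

Choose a free curve $h_1$ through $y_1$, of degree less than $\beta$, that
meets $W_1$. Suppose that $h_i$ has been chosen and that $i<m$. Pick a
general point $p_i$ on $h_i$, so that $p_i\in W_1$. Then choose a free
curve $h_{i+1}$ through $y_{i+1}$, of degree less than $\beta$, that meets
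the non-empty open set $W_1\cap\{q:(p_i,q)\in W\}$. Join $p_i$ to a
general point of $h_{i+1}$ by a very free curve $v_i$ of degree less than
$\beta$.

Gluing the curves $h_1,v_1,h_2,\dots,v_{m-1},h_m$ gives a stable map
$\kappa$ of genus zero and degree less than $2m\beta$. It has smooth
marked points $z_i$, on the source of $h_i$, with $\kappa(z_i)=y_i$. In
the exact sequence
$$
0\to\bigoplus_i v_i^*T_X\otimes\O(-2)
\to\kappa^*T_X\Bigl(-\sum_i z_i\Bigr)
\to\bigoplus_i h_i^*T_X\otimes\O(-1)\to0 ,
$$
the outer terms have no $H^1$. Hence neither has the middle term, and
$\kappa$ can be smoothed with the images of the marked points fixed. A
general smoothing $f$ satisfies $H^1(f^*T_X\otimes\O(-m))=0$. Since
$m\ge2$, it is very free.
\end{proof}

\subsection{The anticanonical degree}

The classical reason for bounding $d(X)$ is that it controls $(-K_X)^n$.
The sharp inequality $(-K_X)^n\le(n+1)^n$ is known for K-semistable $X$ by
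Fujita \cite{F18}, and more generally for $X$ with semistable tangent
bundle by Lyu and Zhang \cite{LZ26}. It fails in general, and the bound of
\cite{KMM92} for arbitrary Fano manifolds is again doubly exponential.

\begin{thm}\label{thm:degree}
A Fano manifold of dimension $n$ and pseudoindex at least $\iota$
satisfies
$$
(-K_X)^n<(n+1)^{n\lfloor n/\iota+3/2\rfloor}.
$$
For fixed $\varepsilon>0$ and $n^\varepsilon\le\iota\le n/4$, the largest
value of $\log(-K_X)^n$ among these manifolds has order
$(n^2/\iota)\log n$.
\end{thm}

\begin{proof}
Let $f$ be a very free curve of degree $d(X)$, and put $x:=f(0)$. The
deformations of $f$ through $x$ sweep out a dense subset of $X$. A
non-zero section of $-jK_X$ is thus non-zero on one of them, and so it
vanishes at $x$ to order at most $j\,d(X)$. Hence
$$
h^0(X,-jK_X)\le\binom{n+j\,d(X)}{n}
$$
for all $j>0$, which gives $(-K_X)^n\le d(X)^n$. Now apply
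theorem~\ref{thm:main}.

For the lower bound, consider the tower in the proof of
theorem~\ref{thm:growth} with $a=\iota$. Then $c\ge\iota$, $m\ge2$ and
$m\ge n/(4\iota)$. The relation $L_{j+1}^c(L_{j+1}-aL_j)=0$ on $X_{j+1}$
shows that
$$
(L_{j+1}^{n_{j+1}})_{X_{j+1}}=a^{n_j}\,(L_j^{n_j})_{X_j}.
$$
Since $-K_X-L_m$ is nef and $n_j\ge jc$, we obtain
$$
\log(-K_X)^n\ge\log L_m^n\ge\frac{c\,m(m-1)}{2}\log\iota
\ge\frac{\varepsilon}{64}\cdot\frac{n^2}{\iota}\log n .
$$
This has the same order as the upper bound.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[C92]{C92}
F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 539--545.

\bibitem[D01]{D01}
O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext,
Springer, 2001.

\bibitem[FM99]{FM99}
M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags I. Case of
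global curve $\P^1$}, Amer. Math. Soc. Transl. Ser.~2 \textbf{194}
(1999), 81--112.

\bibitem[F18]{F18}
K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano
manifolds}, Amer. J. Math. \textbf{140} (2018), 391--414.

\bibitem[FP97]{FP97}
W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum
cohomology}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math.
\textbf{62}, Part~2, Amer. Math. Soc., 1997, 45--96.

\bibitem[G96]{G96}
A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math.
Res. Notices (1996), no.~13, 613--663.

\bibitem[JLR25]{JLR25}
E.~Jovanovic, B.~Lehmann and E.~Riedl, \emph{Optimal bounds in
bend-and-break}, preprint, 2025.

\bibitem[K96]{K96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math.
Grenzgeb. (3) \textbf{32}, Springer, 1996.

\bibitem[KMM92]{KMM92}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and
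boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992),
765--779.

\bibitem[LZ26]{LZ26}
K.~Lyu and K.~Zhang, \emph{Quantized volume comparison for Fano manifolds,
II}, arXiv:2608.17397.

\end{thebibliography}

\end{document}
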